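\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bU}{\mathbb{U}}

\begin{document}

\title[Every countable pattern of cardinal arithmetic]{Realizing every countable pattern of cardinal arithmetic by a cofinality-preserving forcing over a model of $GCH$}
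\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From a supercompact cardinal we show that the classical rules are the only constraints on the values $\aleph_\alpha^{\aleph_\beta}$, for $\alpha,\beta$ below a given countable ordinal, as long as these values stay below $\aleph_{\omega_1}$. All countable indices can be treated at once if $GCH$ is kept on a club. Each pattern is obtained over a model of $GCH$ without changing any cofinality.
\end{abstract}
\maketitle

\section{Introduction}

By Easton's theorem, monotonicity and K\"onig's inequality are the only rules governing the power function on regular cardinals, and any pattern obeying them can be forced over a model of $GCH$ with no change of cofinalities. The singular cardinal problem asks for a complete set of rules when the singular cardinals are included; see \cite{Gitik}.

Much is known at $\aleph_\omega$. Magidor \cite{Magidor} violated $GCH$ there with $\aleph_\omega$ strong limit. Shelah \cite{Shelah} obtained every countable successor gap, and Gitik and Magidor \cite{GM1} did so with $GCH$ below. Gitik and Merimovich \cite{GMer} combined a finite gap at $\aleph_\omega$ with arbitrary behaviour below it. Particular uniform patterns on all cardinals were realized by Foreman and Woodin \cite{FW}, Cummings \cite{Cum} and Merimovich \cite{Mer}. Friedman and Golshani \cite{FG} took up the cofinality-preserving side of Easton's theorem, for a fixed finite gap. Two questions remain. Which gaps, finite or infinite, can be prescribed at many singular cardinals together with the powers of the regular ones? Can these patterns be produced without changing cofinalities?

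We answer both questions for countable indices. Suppose that $2^{\aleph_\alpha}<\aleph_{\omega_1}$ for all $\alpha<\omega_1$, and write
\[
2^{\aleph_\alpha}=\aleph_{F(\alpha)},\qquad \aleph_\alpha^{\aleph_0}=\aleph_{T(\alpha)}.
\]
These two functions determine all exponentiation below $\aleph_{\omega_1}$, since $\aleph_\alpha^{\aleph_\beta}=\aleph_\alpha^{\aleph_0}\cdot 2^{\aleph_\beta}$ for countable $\alpha$. By K\"onig's theorem, Hausdorff's formula and the identity $2^\lambda=(2^{<\lambda})^{\cf\lambda}$, they form an admissible pair in the following sense.

\begin{definition}
A pair of functions $F,T:\omega_1\to\omega_1$ is \emph{admissible} if both are nondecreasing, both take only successor values, and
\begin{enumerate}
\item $F(\alpha)>\alpha$, $T(\alpha)\geq\alpha$ and $F(0)=T(0)$,
\item $T(\alpha+1)=\max\{T(\alpha),\alpha+1\}$,
\item $T(T(\alpha))=T(\alpha)$ and $T(F(\alpha))=F(\alpha)$,
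\item $F(\alpha)=T(\sup_{\beta<\alpha}F(\beta))$ for limit $\alpha$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Assume $GCH$ and let $\kappa$ be $\kappa^{+\omega_1}$-supercompact. Let $(F,T)$ be admissible, with $F(\alpha)=\alpha+1$ for club many $\alpha$. Then $V$ has $\omega_1$-preserving set-generic extensions $V_1\subseteq V_2$ such that:

$(a)$ $V_2$ is a generic extension of $V_1$ with the same cardinals and cofinalities,

$(b)$ $V_1\models GCH$,

$(c)$ in $V_2$, $2^{\aleph_\alpha}=\aleph_{F(\alpha)}$ and $\aleph_\alpha^{\aleph_0}=\aleph_{T(\alpha)}$ for all $\alpha<\omega_1$.
\end{theorem}

The club hypothesis says nothing about bounded initial segments, so on these we get a complete characterization.

\begin{corollary}\label{cor}
Assume $GCH$, let $\kappa$ be $\kappa^{+\omega_1}$-supercompact, and let $\delta<\omega_1$.

$(a)$ For every admissible pair, the conclusion of Theorem \ref{main} holds with $(c)$ restricted to $\alpha<\delta$.

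$(b)$ Let $F:\delta\to\omega_1$. Some $\omega_1$-preserving generic extension satisfies $2^{\aleph_\alpha}=\aleph_{F(\alpha)}$ for all $\alpha<\delta$ if and only if
\begin{itemize}
\item $F$ is nondecreasing,
\item $F(\alpha)$ is a successor ordinal greater than $\alpha$ (K\"onig), and
\item if $F$ is constant on a final segment of a limit ordinal $\alpha<\delta$, then $F(\alpha)$ is that constant (Bukovsk\'y--Hechler).
\end{itemize}
The extension can be taken to be a cofinality-preserving extension of a model of $GCH$.
\end{corollary}

\begin{remark}
For example, we can have $2^{\aleph_\alpha}=\aleph_{\alpha\cdot2+2}$ for all $\alpha<\delta$. Bounds on the indices and on the values are needed, because Silver's theorem and Shelah's inequality $\aleph_\omega^{\aleph_0}<\aleph_{\omega_4}+(2^{\aleph_0})^+$ are further rules. We do not address whether a strong limit $\aleph_\omega$ can have power above $\aleph_{\omega_1}$. Unlike \cite{Mer} and \cite{FG}, we do not violate $GCH$ on a proper class, and we make no claim that our hypothesis is optimal.
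\end{remark}

Here is the plan of the proof. No Prikry-type forcing is defined. We form a directed system of finite iterated ultrapowers $M_s$ with limit $M_\infty$, and give each $M_s$ a generic filter $G_s$ for a product of simple forcing notions. These filters cohere well enough to yield models $M_\infty\subseteq W\subseteq N$ with $N\subseteq M_s[G_s]$ for every $s$. The products collapse many cardinals. However, each cardinal that we care about survives in $M_s[G_s]$ for large $s$, and this suffices to compute the cardinals and the exponentiation of $W$ and $N$. A theorem of Bukovsk\'y then shows that $N$ is generic over $M_\infty$, and elementarity carries the result back to $V$.

Several ideas are borrowed. Viewing Prikry-type extensions inside iterated ultrapowers goes back to Bukovsk\'y \cite{B2} and Dehornoy \cite{Deh}. Decreasing sequences of generic extensions of iterates are used in \cite{BHU} and by Hayut \cite{Hayut}, who treats extender-based forcing and interleaved collapses. Exhausting a countable gap by finite sets comes from \cite{Shelah,GM1}, and our forcing $\bS_l$ imitates the small supports of the long extender forcing of \cite{GM2}. Transferring and altering generic filters are techniques of Woodin (see \cite{CumH}). Using a Cohen generic over $V$ as a generic over an ultrapower appears in \cite{Mer,FG}.

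\section{Extenders}

From now on we assume the hypotheses of Theorem \ref{main}. Limit ordinals are nonzero, and \emph{nonlimit} means zero or successor. A forcing is \emph{$\chi$-closed} if descending sequences of length $<\chi$ have lower bounds.

We use Easton's lemma in the following form. Let $\chi$ be regular and uncountable, $\bR$ be $\chi$-c.c.\ and $\bU$ be $\chi$-closed. Then $\bR$ remains $\chi$-c.c.\ after forcing with $\bU$, and each sequence of ordinals of length $<\chi$ added by $\bR\times\bU$ is added by $\bR$. Consequently $\bR\times\bU$ preserves the property of having cofinality $\geq\chi$, and any two generic filters for $\bR$ and $\bU$ are mutually generic.

\begin{lemma}
There is an unbounded set $\mathcal H\subseteq\kappa$ of inaccessible cardinals such that for all $\mu<\mu'$ in $\mathcal H$ there is an elementary $\pi:H(\mu^{+\omega_1})\to H(\mu'^{+\omega_1})$ with critical point $\mu$ and $\pi(\mu)=\mu'$.
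\end{lemma}
\begin{proof}
Write $\mu\to\mu'$ if such a $\pi$ exists. Let $i:V\to M$ witness the supercompactness, and let $U$ be its normal measure. The restriction of $i$ to $H(\kappa^{+\omega_1})$ belongs to $M$ and shows that $\kappa\to i(\kappa)$ there. So the set $Z$ of inaccessible $\mu$ with $\mu\to\kappa$ is in $U$. For $\mu\in Z$ the witness belongs to $M$, so $Z_\mu=\{\mu':\mu\to\mu'\}\in U$. Let $\mathcal H$ be the intersection of $Z$ with the diagonal intersection of the sets $Z_\mu$.
\end{proof}

Take such a $\pi$ and a countable nonlimit $\gamma$. The cardinals $\theta=\mu^{+\gamma}$ and $\tau=\mu'^{+\gamma}=\pi(\theta)$ are regular, and $|H(\theta)|=\theta$. Let $e:V\to M$ be the ultrapower by the extender whose measures are $\{X\subseteq H(\theta):z\in\pi(X)\}$ for $z\in H(\tau)$. Thus
\[
M=\{e(f)(z): \dom f=H(\theta),\ z\in H(\tau)\}.
\]
It is well founded because $H(\tau)$ is closed under countable sequences. We recall its standard properties (see \cite{CumH}).
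\begin{enumerate}
\item[(E1)] $e$ agrees with $\pi$ on $H(\theta^+)$. So it has critical point $\mu$, and $e(\mu^{+\xi})=\mu'^{+\xi}$ for $\xi\leq\gamma$.
\item[(E2)] $H(\tau)\subseteq M$, and $M$ is closed under sequences of length $<\mu$.
\item[(E3)] $e$ is continuous at ordinals of cofinality $<\mu$ or $>\theta$, and $|e(\zeta)|\leq|\zeta|^\theta\cdot\tau$.
\item[(E4)] If $\bP$ is $\theta^+$-closed, then every dense open subset of $e(\bP)$ in $M$ contains $e(D)$ for some dense open $D\subseteq\bP$.
\end{enumerate}
For (E4), write the given set as $e(f)(z)$ with all values of $f$ dense open, and intersect these values.

Given such embeddings $e_n$, $n<\omega$, their \emph{iteration} starts from $M_0=V$ and uses $j_{n,n+1}=j_{0,n}(e_n):M_n\to M_{n+1}$. Thus $j_{0,n}=e_0\circ\dots\circ e_{n-1}$.

\begin{lemma}\label{wf}
The direct limit of such an iteration is well founded.
\end{lemma}
\begin{proof}
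This is Gaifman's argument. Let $I_k$ be the iteration of $V$ by $\langle e_n:n\geq k\rangle$. If its limit is ill founded, let $\eta_k$ be the least ordinal whose image lies in the ill-founded part. Suppose that some $\eta_k$ exists. Passing to a tail, we may assume that $\eta_0$ is the least of them. For some $k$, an ordinal $\eta<j_{0,k}(\eta_0)$ of $M_k$ is sent into the ill-founded part. The rest of the iteration is $j_{0,k}(I_k)$. By absoluteness and elementarity, $\eta_k$ exists and $j_{0,k}(\eta_k)\leq\eta$. So $\eta_k<\eta_0$, a contradiction.
\end{proof}

\section{Choosing the cardinals}

Call a countable ordinal \emph{good} if it is $\beta+1$ for a nonlimit $\beta$. Let $A$ be the set of limit ordinals $a<\omega_1$ such that $T(\beta)<a$ for all $\beta<a$, and $T(a)>a+1$. The intervals $[a,T(a)]$, $a\in A$, are pairwise disjoint. We call them \emph{targets}, and we call an ordinal \emph{free} if it lies in no target. Every value of $F$ or $T$ is a fixed point of $T$, and $T$ has no fixed point in $[a,T(a))$. Hence
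\begin{equation}\label{free}
\begin{gathered}
F(\beta)+1\text{ and }T(\beta)+1\text{ are good and free},\\
F(\beta)\geq T(a)\text{ whenever }a\in A\text{ and }\beta\geq a.
\end{gathered}
\end{equation}

Fix a club in $\omega_1$ consisting of $0$ and of limit ordinals $\delta$ which are closed under $F$ and satisfy $F(\delta)=\delta+1$. Since $T(\beta)\leq T(F(\beta))=F(\beta)$, its members are free. The intervals $[\delta,\delta')$ between consecutive members are called \emph{segments}. Each segment is closed under $F$ and $T$, and each target lies in one segment.

For each segment $I$ which meets $A$ we introduce an $\omega$-sequence of \emph{levels}. We write $l\prec m$ if $l$ comes before $m$ in one of these sequences. To each level $l$ of $I$ assign an ordinal $a_l\in A\cap I$ and a finite set $D_l$ of good ordinals from the target of $a_l$, with $a_l+2\in D_l$. Do this so that each $a\in A$ equals $a_l$ for infinitely many $l$, and each good ordinal in the target of $a$ belongs to $D_l$ for all but finitely many of these $l$.

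\begin{lemma}\label{blocks}
There are pairwise disjoint intervals $B_l=[b_l,b_l+|D_l|+1]$ of free successor ordinals, with $B_l$ below $a_l$ and in the same segment, such that:

$(a)$ if $l\prec m$ and $b_l<a_m$, then $\max B_l<b_m$,

$(b)$ for each $\beta$, only finitely many $l$ satisfy $b_l\leq\beta<a_l$.
\end{lemma}
\begin{proof}
Enumerate a segment $I$ as $\langle\beta_k:k<\omega\rangle$, and let $m$ be its $k$-th level. Choose $\zeta\in I\cap a_m$ above those of $\beta_0,\dots,\beta_k$, and those earlier intervals, which lie below $a_m$. If $\zeta$ is in a target, replace it by the top of that target, which is still below $a_m$. Targets begin at limit ordinals, so $(\zeta,\zeta+\omega)$ consists of free ordinals below $a_m$. Put $b_m=\zeta+1$.
\end{proof}

We now choose the cardinals $\lambda_\beta$ whose images will become the $\aleph_\beta$.

\begin{definition}
Define an increasing continuous sequence $\langle\lambda_\beta:\beta\leq\omega_1+2\rangle$ by $\lambda_0=\omega$ and $\lambda_{\beta+1}=\lambda_\beta^+$, with the following exceptions.
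\begin{enumerate}
\item For $a\in A$, $\lambda_{a+2}$ is the least member of $\mathcal H$ above $\lambda_{a+1}$.
\item Let $l$ be a level. Write $T(a_l)=a_l+2+\gamma_l$, and list $D_l$ as $a_l+2+\xi_i$ for $1\leq i\leq n$, where $0=\xi_1<\dots<\xi_n$. Let $\kappa_l$ be the least member of $\mathcal H$ above $\lambda_{b_l}$, let $\theta_l=\kappa_l^{+\gamma_l}$, and put
\[
\lambda_{b_l+i}=\kappa_l^{+\xi_i}\quad(1\leq i\leq n),\qquad\lambda_{b_l+n+1}=\theta_l^+.
\]
\end{enumerate}
\end{definition}

If $\beta$ is nonlimit then $\lambda_\beta$ is regular. If $\beta$ is good then $\lambda_\beta$ is inaccessible or the successor of a regular cardinal. Also $\lambda_1=\omega_1$, and $\lambda_{\beta+1}=\lambda_\beta^+$ for limit $\beta$.

Let $e_l$ be the embedding of Section 2 for $\mu=\kappa_l$, $\mu'=\lambda_{a_l+2}$ and $\gamma=\gamma_l$. It sends $\theta_l$ to $\tau_l=\lambda_{T(a_l)}$, and it sends $\lambda_{b_l+1},\dots,\lambda_{b_l+n}$ to the cardinals $\lambda_\beta$, $\beta\in D_l$.

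\begin{definition}
A \emph{state} is a finite set $s$ of levels closed under $\prec$-predecessors. A level $l\notin s$ is \emph{available} at $s$ if $s\cup\{l\}$ is a state. A state $s$ \emph{settles} a good ordinal $\varphi$ if for every level $l\notin s$,
\[
\varphi<b_l\quad\text{or}\quad\varphi\in D_l\quad\text{or}\quad\varphi>T(a_l).
\]
\end{definition}

The states are directed under inclusion. By Lemma \ref{blocks}$(b)$ and the choice of the sets $D_l$, each good ordinal is settled by all sufficiently large states. By Lemma \ref{blocks}$(a)$, every state containing $l$ settles $\max B_l$.

\section{Definition of the forcing notions $\bQ_s$ and $\bK_s$}

For regular $c$, $\Col(c,<d)$ consists of the partial functions $p$ on $[c,d)\times c$ of size $<c$ with $p(\eta,\zeta)<\eta$. The forcing $\Add(c,X)$ consists of the partial functions from $X\times c$ to $2$ of size $<c$.

Let $s$ be a state and $\beta<\omega_1$. Let $l_0\prec l_1\prec\cdots$ be the levels of the segment of $\beta$ which are not in $s$, and put
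\[
\nu_s(\beta)=\sup_n\ (e_{l_0}\circ\dots\circ e_{l_{n-1}})(\lambda_{F(\beta)}).
\]
If the segment has no levels, put $\nu_s(\beta)=\lambda_{F(\beta)}$. Within a segment $\nu_s$ is nondecreasing, and its values are at most $\lambda_{\delta'}$, where $\delta'$ is the end of the segment. If $l$ is available at $s$ and belongs to the segment of $\beta$, then (E3) gives
\begin{equation}\label{nu}
e_l(\nu_{s\cup\{l\}}(\beta))=\nu_s(\beta).
\end{equation}

\begin{definition}
$\bQ_s$ is the full support product of the following factors. Each factor has a stated \emph{closure} $c$, and is $c$-closed.
\begin{enumerate}
\item For nonlimit $\beta<\omega_1$, the collapse $\bL_\beta=\Col(\lambda_\beta,<\lambda_{\beta+1})$, of closure $\lambda_\beta$.
\item For $l\notin s$ and $b_l\leq\beta<\max B_l$, the \emph{guide} $\Col(e_l(\lambda_\beta),<e_l(\lambda_{\beta+1}))$, computed in $V$, of closure $e_l(\lambda_\beta)$.
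\item For nonlimit $\beta<\omega_1$, the forcing $\bA_\beta=\Add(\lambda_\beta,\lambda_{F(\beta)})$ and its \emph{reserve} $\Add(\lambda_\beta,\nu_s(\beta))$, both of closure $\lambda_\beta$.
\item For every level $l$, the forcing $\bC_l$ of partial functions from $\tau_l$ to $\theta_l$ of size $\leq\lambda_{a_l}$, of closure $\lambda_{a_l+1}$.
\item For $l\notin s$, the forcing $\bS_l$ of partial functions from $\tau_l$ to $2$ of size $\leq\lambda_{a_l}$ which take the value $1$ fewer than $\kappa_l$ times, of closure $\kappa_l$.
\end{enumerate}
$\bK_s$ is the product of the factors in (1) and (2). We write $\bQ_s^{<\chi}$ and $\bQ_s^{\geq\chi}$ for the products of the factors of closure $<\chi$ and $\geq\chi$, and similarly for $\bK_s$.
\end{definition}

Each factor belongs to the segment of its index $\beta$ or $l$. If $s\subseteq t$, then $\bQ_t$ is obtained from $\bQ_s$ by deleting coordinates. Also $|\bQ_s|\leq\lambda_{\omega_1+1}$.

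\begin{lemma}\label{split}
Suppose $s$ settles $\varphi$, and let $\chi=\lambda_\varphi$. Then $\bQ_s^{\geq\chi}$ is $\chi$-closed and $\bQ_s^{<\chi}$ is $\chi$-c.c. The same holds for $\bK_s$. In particular both forcings preserve the property of having cofinality $\geq\chi$.
\end{lemma}
\begin{proof}
Closure is clear. There are only countably many factors of closure $<\chi$. We check that in each of them, every coordinate has fewer than $\chi$ possible values. This needs an argument only for a guide of a level $l\notin s$. Here $\varphi<b_l$ is impossible. If $\varphi>T(a_l)$, then $e_l(\theta_l^+)\leq\tau_l^+\leq\chi$. If $\varphi\in D_l$, then $\chi=e_l(\lambda_{\beta'})$ for some $\beta'\in B_l$, and the guides of closure $<\chi$ are those with $\beta+1\leq\beta'$. In both cases the collapse ends at or below $\chi$.

Next, if $\bS_l$ has closure $<\chi$, then $\varphi\geq a_l+2$, so $\lambda_{a_l+1}<\chi$. It follows that there is a regular $\rho<\chi$ such that all conditions of $\bQ_s^{<\chi}$ have size $<\rho$. (For $\chi=\omega_1$ there are just three factors, with finite conditions.) By $GCH$, and since $\chi$ is inaccessible or the successor of a regular cardinal, $|\zeta|^{<\rho}<\chi$ for all $\zeta<\chi$. Conditions which agree on their common domain are compatible, so the $\Delta$-system lemma gives the chain condition.
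\end{proof}

\begin{lemma}\label{fix}
Suppose $s$ settles a free ordinal $\varphi$, and let $\chi=\lambda_\varphi$. Then $e_l(\chi)=\chi$ for all $l\notin s$, and $\nu_s(\beta)<\chi$ whenever $F(\beta)<\varphi$.
\end{lemma}
\begin{proof}
For $l\notin s$ we have $\chi<\kappa_l$ or $\tau_l<\chi$. In the second case $|\zeta|^{\theta_l}\cdot\tau_l<\chi$ for all $\zeta<\chi$, so $e_l(\chi)=\chi$ by (E3). The last assertion follows because $\cf\chi>\omega$.
\end{proof}

\begin{lemma}\label{arith}
Suppose $s$ settles $\varphi\geq2$, and let $\chi=\lambda_\varphi$.

$(a)$ $\bK_s$ forces that $|\zeta|^{\aleph_0}<\chi$ for all $\zeta<\chi$. So does $\bQ_s$, if $\varphi$ is free and $\varphi>F(0)$.

$(b)$ Let $\beta$ be nonlimit, and suppose that $s$ also settles $\beta+1$. If $\varphi=\beta+2$, then $\bK_s$ forces $2^{\lambda_\beta}<\chi$. If $\varphi=F(\beta)+1$, then $\bQ_s$ forces $2^{\lambda_\beta}<\chi$.
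\end{lemma}
\begin{proof}
$(a)$ By Easton's lemma, all new $\omega$-sequences are added by the factors of closure $\omega$. Their product is c.c.c., and it has size $<\chi$, by Lemma \ref{fix} in the case of $\bQ_s$. Now count names.

$(b)$ All new subsets of $\lambda_\beta$ are added by the factors of closure $<\lambda_{\beta+1}$, whose product is $\lambda_{\beta+1}$-c.c. The collapses and guides among them have at most $\lambda_{\beta+1}$ coordinates. This gives the claim for $\bK_s$.

Now let $\varphi=F(\beta)+1$, which is free by \eqref{free}. The factors in (3) with index $\leq\beta$ have fewer than $\chi$ coordinates, by Lemma \ref{fix}. If $\bC_l$ or $\bS_l$ has closure $<\lambda_{\beta+1}$, then $a_l<\beta$, so $\tau_l\leq\lambda_{F(\beta)}$ by \eqref{free}. Hence there is a regular $\nu$ with $\lambda_{\beta+1}\leq\nu<\chi$ and $|\bQ_s^{<\lambda_{\beta+1}}|\leq\nu$. There are at most $\nu^{<\lambda_{\beta+1}}=\nu$ nice names for subsets of $\lambda_\beta$.
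\end{proof}

\section{Finding generic filters}

If $G$ is generic for $\bQ_s$, or for an image of $\bQ_s$ under an elementary embedding, then $G(\bP)$ denotes its part on the factor $\bP$, or on the image of $\bP$.

\begin{lemma}\label{step}
Let $l$ be available at $s$, let $t=s\cup\{l\}$, and let $e=e_l:V\to M$. There is a $\bQ_s$-name which, for each generic $G$, yields an $e(\bQ_t)$-generic filter $G'$ over $M$ with the following properties.

$(a)$ $e''G(\bP)\subseteq G'(\bP)$ if $\bP$ is $\bL_\beta$ or $\bA_\beta$ with $\beta\notin B_l$, or $\bC_m$ with $m\neq l$, or $\bS_m$ with $m\notin t$.

$(b)$ Let $f=\bigcup G(\bC_l)$ and $f'=\bigcup G'(\bC_l)$, and let $S$ be the set on which $\bigcup G(\bS_l)$ takes the value $1$. For $\xi<\tau_l$,
\[
f'(e(\xi))=\begin{cases}\xi&\text{if }\xi\in S,\\ e(f(\xi))&\text{otherwise.}\end{cases}
\]

$(c)$ On the segments before that of $l$, $G'$ equals $G$. On the later segments it is generated by $e''G$. On the segment of $l$ it is computed from the part of $G$ on that segment, by a rule which depends only on $l$.

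$(d)$ The part of $G'$ on $e(\bK_t)$ depends only on the part of $G$ on $\bK_s$. On $e(\bK_t^{\geq\theta_l^+})$ it is generated by $e''G$.
\end{lemma}
\begin{proof}
Write $\theta=\theta_l$, $\tau=\tau_l$, $\bU=\bQ_t^{\geq\theta^+}$ and $\bR=\bQ_t^{<\theta^+}$. Since $t$ settles $\max B_l$, the forcing $\bU$ is $\theta^+$-closed and $\bR$ is $\theta^+$-c.c. By Easton's lemma in $M$, it is enough to find $M$-generic filters for $e(\bU)$ and $e(\bR)$ separately. The two constructions may use the same coordinates of $G$.

Let $G_{\bU}$ be the filter induced by $G$ on $\bU$. Note that $\bC_l$ is a factor of $\bU$ and $\bS_l$ is not. For $p\in G_{\bU}$ let $x_p=S\cap\dom p(\bC_l)$. Some condition in $G(\bS_l)$ has domain containing $\dom p(\bC_l)$, so $x_p$ is in $V$ and has size $<\kappa_l$. Let $p^*$ be obtained from $e(p)$ by changing the value of its $e(\bC_l)$-part at $e(\xi)$ to $\xi$, for each $\xi\in x_p$. Since $e(\theta)=\tau$, (E2) shows that $p^*\in e(\bU)$. If $p\leq q$ then $p^*\leq q^*$.

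\begin{claim}
The conditions $p^*$, $p\in G_{\bU}$, generate an $e(\bU)$-generic filter over $M$.
\end{claim}
\begin{proof}
By (E4) it suffices to meet $e(D)$ for each dense open $D\subseteq\bU$. We use a density argument in $\bS_l\times\bU$. Given $(u,p)$, let $x=u^{-1}\{1\}$, and extend $p$ so that $x\subseteq\dom p(\bC_l)$. There are at most $\theta$ functions from $x$ to $\theta$. Treating them one at a time and using $\theta^+$-closure, find $p'\leq p$ such that every condition obtained from $p'$ by altering $p'(\bC_l)$ on $x$ lies in $D$. Extend $u$ by zeros to a condition $u'$ whose domain contains $\dom p'(\bC_l)$.

Some such pair $(u',p')$ lies in $G(\bS_l)\times G_{\bU}$. Then $x_{p'}=x$, so $(p')^*$ is an alteration of $e(p')$ on $e''x=e(x)$. By elementarity $(p')^*\in e(D)$.
\end{proof}

The forcing $e(\bR)$ is a countable product. Let $\bR^*$ be the product with the same coordinates, values and closures, but with its conditions taken from $V$. This makes sense because the closures are at most $\tau$ and are regular in $V$.

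\begin{claim}
$\bR^*$ is isomorphic to the restriction of $\bQ_s$ to a set of coordinates.
\end{claim}
\begin{proof}
Let $I$ be the segment of $l$. The factors of $\bR$ are of four kinds.

(i) The factors from earlier segments, the $\bL_\beta$ with $\beta<b_l$, and all guides, $\bC_m$ and $\bS_m$ occurring in $\bR$. In the last three cases $T(a_m)<b_l$, where $m$ is the level concerned, because $t$ settles $\max B_l$ and $B_l$ consists of free ordinals. So all these factors lie in $V_{\kappa_l}$ and are fixed by $e$. We match each with itself.

(ii) $\bL_\beta$ for $b_l\leq\beta<\max B_l$. The $V$-version of $e(\bL_\beta)$ is the corresponding guide of $l$, which is a factor of $\bQ_s$.

(iii) $\bA_\beta$ and its reserve, for $\beta\in I$ with $\beta\leq b_l$. By \eqref{nu}, their images together form $\Add(\lambda_\beta,X_\beta)$, where $X_\beta$ is the disjoint union of $e(\lambda_{F(\beta)})$ and $\nu_s(\beta)$. As $e(\lambda_{F(\beta)})\leq\nu_s(\beta)$, we can inject $X_\beta$ into the disjoint union of $\lambda_{F(\beta)}$ and $\nu_s(\beta)$, sending $e(\xi)$ in the first part to $\xi$ in the first part. This uses $\bA_\beta$ and its reserve in $\bQ_s$.

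(iv) $\bA_\beta$ and its reserve, for $b_l<\beta<\max B_l$. Here $e(\lambda_\beta)=\lambda_{\beta'}$ for some $\beta'\in D_l$, and the $V$-versions of the images form $\Add(\lambda_{\beta'},X_\beta)$, with $X_\beta$ as in (iii). Since $\nu_s(\beta)\leq\nu_s(\beta')$, we can inject $X_\beta$ into $\nu_s(\beta')$. This uses the reserve of $\beta'$.

No factor of $\bQ_s$ has been used twice.
\end{proof}

We fix these injections once for each $l$. Then $G$ induces an $\bR^*$-generic filter $G^*$ over $V$.

\begin{claim}
$G^*\cap e(\bR)$ is $e(\bR)$-generic over $M$.
\end{claim}
\begin{proof}
Let $\mathcal A\in M$ be a maximal antichain of $e(\bR)$, and let $X$ be the set of coordinates occurring in its members. In $M$, the sets $\mathcal A$ and $X$ have size $\leq\tau$, and each coordinate has at most $\tau$ possible values. Let $q\in\bR^*$. In each factor, $q\restriction X$ is a subset of size $<\tau$ of a set which has size $\leq\tau$ in $M$. By (E2), $q\restriction X\in e(\bR)$. So $q\restriction X$ is compatible with a member of $\mathcal A$, and hence so is $q$. Thus $\mathcal A$ is maximal in $\bR^*$, and $G^*$ meets it.
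\end{proof}

Let $G'$ be the product of the two filters. Properties $(b)$--$(d)$ can be read off from the construction. So can $(a)$, since in case (iii) a condition $p\in\bA_\beta$ has size $<\kappa_l$ and therefore $e(p)=e''p$.
\end{proof}

\section{Iterating the ultrapowers}

Let $G_\emptyset$ be $\bQ_\emptyset$-generic over $M_\emptyset=V$. Given a state $s$, add its levels one at a time, each being available when it is added. Suppose we have reached $j_{\emptyset,u}:V\to M_u$ and a $j_{\emptyset,u}(\bQ_u)$-generic filter $G_u$ over $M_u$. To add $l$, apply $j_{\emptyset,u}(e_l)$ to $M_u$, and obtain the next filter from $G_u$ by the $j_{\emptyset,u}$-image of the name in Lemma \ref{step}.

\begin{lemma}
The resulting model $M_s$, filter $G_s$ and embeddings $j_{u,s}:M_u\to M_s$, for states $u\subseteq s$, do not depend on the order in which the levels are added.
\end{lemma}
\begin{proof}
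It suffices to interchange two consecutive steps $l,m$ from different segments. By elementarity we may suppose that they are performed over $V$, starting from a generic $G$ for some $\bQ_u$. Let $l$ be in the earlier segment. Its extender lies in $V_{\kappa_m}$, and the ultrapower by $e_m$ is closed under $\theta_l$-sequences. So $e_m(e_l)$ is the restriction of $e_l$ to that ultrapower. Both orders therefore give the same model and the embedding
\[
e_m(e_l)\circ e_m=e_l\circ e_m=e_l(e_m)\circ e_l.
\]

Split the filters into a low part, on the segments up to that of $l$, and a high part, and apply Lemma \ref{step}$(c)$. Step $m$ leaves the low part unchanged and fixes the rule by which step $l$ acts on it. So the final low parts agree.

Let $H$ be the high part of $G$, and let $\dot J^H$ be the high part which step $m$ computes from it. If $m$ comes first, the final high part is generated by $e_l''\dot J^H$. If $l$ comes first, it is $e_l(\dot J)^{H'}$, where $H'$ is generated by $e_l''H$. Since $e_l$ lifts to $V[H]$, the second filter contains the first. Both are generic, so they are equal.
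\end{proof}

Let $M_\infty$ be the direct limit of the models $M_s$, with maps $j_{s,\infty}$. Countably many states are always contained in members of one increasing $\omega$-chain, so $M_\infty$ is well founded by Lemma \ref{wf}. For $x\in V$ write $x^s=j_{\emptyset,s}(x)$ and $x^\infty=j_{\emptyset,\infty}(x)$, and put $\Lambda_\beta=\lambda_\beta^\infty$. All critical points are inaccessible, so $F$ and $T$ are fixed, and the sequence of the $\Lambda_\beta$ is continuous.

Let $K_s$ be the part of $G_s$ on the image of $\bK_s$. The system of models above $s$ is definable in $M_s$. The system $\langle G_t:t\supseteq s\rangle$ belongs to $M_s[G_s]$, and $\langle K_t:t\supseteq s\rangle$ belongs to $M_s[K_s]$. By elementarity, the lemmas of Section 4 about $\bQ_s$ and $\bK_s$ apply to $M_s[G_s]$ and $M_s[K_s]$.

\begin{lemma}\label{limit}
$(a)$ If $s$ settles a free ordinal $\varphi\geq2$, then $\lambda_\varphi^t=\Lambda_\varphi$ for all $t\supseteq s$.

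$(b)$ If $\beta\leq\omega_1+1$ is nonlimit and $s$ contains the level $l$ with $\beta\in B_l$, if there is one, then $j_{s,\infty}''\lambda_\beta^s$ is cofinal in $\Lambda_\beta$.

$(c)$ For each $\beta<\omega_1$ and each $s$ there is a chain of states $s=s_0\subseteq s_1\subseteq\cdots$, adding at most one level at a time, such that every ordinal below $\Lambda_\beta$ is in the range of some $j_{s_n,\infty}$.
\end{lemma}
\begin{proof}
$(a)$ By Lemma \ref{fix}, every $j_{s,t}$ fixes $\chi=\lambda_\varphi^s$. Work in $M_s$, where $\chi\geq\omega_2$ is regular. For $\zeta<\chi$, the ordinal $j_{s,\infty}(\zeta)$ is a direct limit of at most $\omega_1$ ordinals below $\chi$, so it is below $\chi$. Every ordinal below $\Lambda_\varphi$ has the form $j_{t,\infty}(\zeta)$ with $\zeta<\chi$, and $j_{t,\infty}(\zeta)\leq j_{s,\infty}(\zeta)$. Hence $\Lambda_\varphi=\chi$.

$(b)$ By (E3), $e_l$ is continuous at $\lambda_\beta$ unless $\beta\in B_l$. So each $j_{s,t}$ is continuous at $\lambda_\beta^s$.

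$(c)$ Let the chain exhaust the countably many levels of the segments up to that of $\beta$. Any state is contained in one which is obtained from some $s_n$ by adding levels of later segments. These last steps have critical points above $\lambda_\beta^{s_n}$.
\end{proof}

Let $\bP$ be one of the factors $\bL_\beta$, $\bA_\beta$, $\bC_m$. By Lemma \ref{step}$(a)$, we have $j_{s,t}''G_s(\bP)\subseteq G_t(\bP)$ for all sufficiently large $s$ and all $t\supseteq s$. Let $G_\infty(\bP)$ be the filter generated by the sets $j_{s,\infty}''G_s(\bP)$ for these $s$. It is $\bP^\infty$-generic over $M_\infty$, because each dense set comes from some $M_s$.

\begin{definition}
Let $X$ be the sequence of all the filters $G_\infty(\bL_\beta)$. Let $Y$ be the sequence of all the filters $G_\infty(\bA_\beta)$ and $G_\infty(\bC_m)$. Put
\[
W=M_\infty[X],\qquad N=M_\infty[X,Y].
\]
\end{definition}

Here $M_\infty[X]$ is the least inner model which includes $M_\infty$ and contains $X$. Since $X$ and $Y$ can be coded as subsets of a set in $M_\infty$, both $W$ and $N$ satisfy $ZFC$. For any $s$, the sequences $X$ and $Y$ are determined by the states above $s$. Hence
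\begin{equation}\label{inside}
W\subseteq M_s[K_s]\quad\text{and}\quad N\subseteq M_s[G_s]\qquad\text{for every state }s.
\end{equation}

\section{Cardinal structure and the power function in $N$}

\begin{lemma}\label{cards}
For nonlimit $\beta\leq\omega_1+1$, $\Lambda_\beta$ is regular in $N$. For all $\beta\leq\omega_1+1$, $\aleph_\beta^W=\aleph_\beta^N=\Lambda_\beta$.
\end{lemma}
\begin{proof}
No ordinal strictly between $\Lambda_\beta$ and $\Lambda_{\beta+1}$ is a cardinal of $W$. For countable nonlimit $\beta$ this is due to $G_\infty(\bL_\beta)$, and for limit $\beta$ it is already true in $M_\infty$. So it suffices to prove the first assertion.

Suppose it fails for $\beta$. The $\Lambda_\alpha$ with $\alpha$ a limit are singular, so $\cf^N(\Lambda_\beta)=\Lambda_\alpha$ for a countable nonlimit $\alpha<\beta$. Choose $s$ which settles $\alpha+1$ and is as in Lemma \ref{limit}$(b)$ for both $\alpha$ and $\beta$. By \eqref{inside}, in $M_s[G_s]$ we have
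\[
\cf(\lambda_\beta^s)=\cf(\Lambda_\beta)=\cf(\Lambda_\alpha)=\cf(\lambda_\alpha^s)<\lambda_{\alpha+1}^s.
\]
But in $M_s$ the cardinal $\lambda_\beta^s$ is regular and at least $\lambda_{\alpha+1}^s$. This contradicts Lemma \ref{split}.
\end{proof}

\begin{lemma}\label{lower}
For $a\in A$, $N\models\Lambda_a^{\aleph_0}\geq\Lambda_{T(a)}$.
\end{lemma}
\begin{proof}
Let $\tau=\lambda_{T(a)}$ and $L=\{l:a_l=a\}$. For $l\in L$ let $f_l=\bigcup G_\infty(\bC_l)$, a function from $\tau^\infty$ into $\Lambda_a$. For $\eta<\tau^\infty$ put $y_\eta=\langle f_l(\eta):l\in L\rangle$. The sequence of all the $y_\eta$ lies in $N$, where $\tau^\infty$ is regular. So it is enough to find unboundedly many $\eta$ such that $y_\eta$ differs from all earlier terms.

Let $Z$ be the set of $\xi<\tau$ such that for every $l\in L$, the function $\bigcup G_\emptyset(\bS_l)$ takes the value $1$ at $\xi$, and $\xi\notin e_l''\theta_l$. A condition mentions at most $\lambda_a<\tau$ coordinates of these factors, and $|\bigcup_{l\in L}e_l''\theta_l|\leq\lambda_a$. By genericity, $Z$ is unbounded in $\tau$. Since $T(a)$ lies in no $B_l$, the set $\{\xi^\infty:\xi\in Z\}$ is unbounded in $\tau^\infty$ by Lemma \ref{limit}$(b)$.

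Let $\xi\in Z$ and $\eta<\xi^\infty$. Choose $s$ so that $\eta=j_{s,\infty}(\bar\eta)$ for some $\bar\eta$, and some $l\in L$ is available at $s$. Put $t=s\cup\{l\}$ and $f'=\bigcup G_t(\bC_l)$. By Lemma \ref{step}$(a)$, $\bigcup G_s(\bS_l)$ takes the value $1$ at $\xi^s$. By Lemma \ref{step}$(b)$, therefore, $f'(\xi^t)=\xi^s$, while $f'(j_{s,t}(\bar\eta))$ is either $\bar\eta$ or a member of $j_{s,t}''\theta_l^s$. Now $\bar\eta\neq\xi^s$, and $\xi^s\notin j_{s,t}''\theta_l^s$ by elementarity. So the two values differ. From $t$ on the filters for $\bC_l$ cohere, and hence $f_l(\xi^\infty)\neq f_l(\eta)$.
\end{proof}

\begin{lemma}\label{upper}
The following hold in $N$.

$(a)$ $\Lambda_\beta^{\aleph_0}\leq\Lambda_{T(\beta)}$ for all $\beta<\omega_1$.

$(b)$ $2^{\Lambda_\beta}=\Lambda_{F(\beta)}$ for nonlimit $\beta<\omega_1$.
\end{lemma}
\begin{proof}
$(a)$ The ordinal $\varphi=T(\beta)+1$ is good, free and greater than $F(0)$. Let $s$ settle it. By Lemmas \ref{limit}$(a)$ and \ref{arith}$(a)$, $\Lambda_\beta^{\aleph_0}<\Lambda_\varphi$ in $M_s[G_s]$. By \eqref{inside}, $N$ contains no injection from $\Lambda_\varphi$ into the $\omega$-sequences from $\Lambda_\beta$.

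$(b)$ The filter $G_\infty(\bA_\beta)$ gives the lower bound. For the upper bound let $\varphi=F(\beta)+1$, let $s$ settle $\varphi$ and $\beta+1$, and take $\langle s_n:n<\omega\rangle$ as in Lemma \ref{limit}$(c)$. Let $P_n$ be the power set of $\lambda_\beta^{s_n}$ in $M_{s_n}[G_{s_n}]$. By Lemmas \ref{arith}$(b)$ and \ref{limit}$(a)$, $P_n$ has size $<\Lambda_\varphi$ in that model, and so also in $M_s[G_s]$.

If $x\in N$ and $x\subseteq\Lambda_\beta$, then $j_{s_n,\infty}^{-1}[x]\in P_n$ by \eqref{inside}, and these preimages determine $x$. So $M_s[G_s]$ contains an injection from $\mathcal P(\Lambda_\beta)\cap N$ into $\prod_nP_n$. There $\Lambda_\varphi$ is regular, and the product has size $<\Lambda_\varphi$ by Lemma \ref{arith}$(a)$.
\end{proof}

\begin{theorem}\label{N}
In $N$, $2^{\aleph_\alpha}=\aleph_{F(\alpha)}$ and $\aleph_\alpha^{\aleph_0}=\aleph_{T(\alpha)}$ for all $\alpha<\omega_1$.
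\end{theorem}
\begin{proof}
We prove the second equality by induction. For $\alpha=0$ it is Lemma \ref{upper}$(b)$, and the successor step is Hausdorff's formula. For limit $\alpha$, by Lemma \ref{upper}$(a)$ we need only the lower bound. If $T(\beta)\geq\alpha$ for some $\beta<\alpha$, then $T(\alpha)=T(\beta)$ and the induction hypothesis applies. Otherwise either $T(\alpha)=\alpha+1$ and we use K\"onig's theorem, or $\alpha\in A$ and we use Lemma \ref{lower}.

The first equality is Lemma \ref{upper}$(b)$ for nonlimit $\alpha$. For limit $\alpha$ it follows by induction from $2^{\aleph_\alpha}=(2^{<\aleph_\alpha})^{\aleph_0}$ and clause (4) of admissibility.
\end{proof}

\section{The power function in $W$}

The counting in Lemma \ref{upper} depended on $\varphi$ being free, so it does not give $GCH$ inside a target. For $W$ we use instead the fact that the embeddings lift to the closed part of $\bK_s$. Call a function on a regular cardinal $\chi$ \emph{narrow} if its range has size $<\chi$.

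\begin{lemma}\label{narrow}
Suppose $s$ settles $\varphi$, and let $\chi=\lambda_\varphi$. Let $l$ be available at $s$, $t=s\cup\{l\}$ and $e=e_l:V\to M$. Let $\dot g$ be a $\bK_t$-name for a narrow function on $\chi$. If $K$ is $\bK_s$-generic and $K'$ is the $e(\bK_t)$-generic filter given by Lemma \ref{step}, then the function $\xi\mapsto e(\dot g)^{K'}(e(\xi))$ on $\chi$ is narrow in $V[K]$.
\end{lemma}
\begin{proof}
If $\varphi<b_l$, then $e$ is the identity on $\chi+1$, and the function is already narrow in $M[K']$. Otherwise $\varphi\geq a_l+2$. Put $\theta=\theta_l$ and $\bR=\bK_t^{<\theta^+}$, and let $H$ and $H'$ be the parts of $K$ and $K'$ on $\bK_t^{\geq\theta^+}$ and on its image. By Lemma \ref{step}$(d)$, $e$ lifts to $e:V[H]\to M[H']$.

Work in $V[H]$, which has no new $\theta$-sequences of ordinals. There $\bR$ is $\theta^+$-c.c.\ and has size $\theta^+<\chi$, and $\dot g$ becomes an $\bR$-name. So there are $\zeta<\chi$ and an $\bR$-name $\dot h$ for a function from $\chi$ to $\zeta$ which is forced to have the same fibres as $\dot g$. Each $\dot h(\xi)$ is described by a function from a maximal antichain of $\bR$ into $\zeta$. The number of such descriptions is at most $(\theta^+\cdot|\zeta|)^\theta<\chi$.

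If $\xi$ and $\xi'$ have the same description, then $\bR$ forces $\dot g(\xi)=\dot g(\xi')$. By elementarity of the lifted embedding, $e(\dot g)^{K'}$ takes the same value at $e(\xi)$ and $e(\xi')$.
\end{proof}

\begin{theorem}\label{W}
In $W$, $2^{\aleph_\beta}=\aleph_{\beta+1}$ for all $\beta\leq\omega_1$.
\end{theorem}
\begin{proof}
Let $\beta$ be the least counterexample. By Silver's theorem $\beta$ is countable. Put $\chi=\lambda_{\beta+2}$. In $W$ there is an injection $x:\chi^\infty\to\mathcal P(\Lambda_\beta)$. If $\beta$ is a limit, then $\Lambda_\beta$ is a strong limit of countable cofinality in $W$, and we can require in addition that all values of $x$ have order type $\omega$. Such an injection lies in $L[z^\infty,X]$, where $z\in V$ is a set of ordinals coding a large enough rank of $V$. Let $x$ be the least one in the canonical well-ordering of that model.

Choose $s$ which settles $\beta+2$, and also $\beta+1$ if $\beta$ is nonlimit. For $t\supseteq s$ define
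\[
g_t(\xi)=j_{t,\infty}^{-1}\big[x(j_{t,\infty}(\xi))\big]\qquad(\xi<\chi^t).
\]
This function is definable in $M_t[K_t]$ from $K_t$ and parameters in the range of $j_{\emptyset,t}$. So it is the value of $j_{\emptyset,t}(\dot g_t)$ for a $\bK_t$-name $\dot g_t\in V$. We may assume that $\dot g_t$ is forced to be a function from $\chi$ into the subsets of $\lambda_\beta$, and into the countable subsets if $\beta$ is a limit. By Lemma \ref{arith}, $\dot g_t$ is forced to be narrow.

Take $\langle s_n:n<\omega\rangle$ as in Lemma \ref{limit}$(c)$. Applying Lemma \ref{narrow} once for each level of $s_n\setminus s$, we see that
\[
h_n(\xi)=g_{s_n}(j_{s,s_n}(\xi))\qquad(\xi<\chi^s)
\]
is narrow in $M_s[K_s]$. By Lemma \ref{arith}$(a)$, so is $\xi\mapsto\langle h_n(\xi):n<\omega\rangle$. But this sequence determines $x(j_{s,\infty}(\xi))$, so the last map is injective. This is a contradiction.
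\end{proof}

\section{Completing the proof}

We use the following theorem of Bukovsk\'y \cite{B1}; see also \cite{FFS}. Let $M$ be an inner model of $N$, both satisfying $ZFC$, and let $\Theta$ be regular and uncountable in $M$. Suppose that for every function $f\in N$ from an ordinal into the ordinals there is a function $\Psi\in M$ with $f(\xi)\in\Psi(\xi)$ and $|\Psi(\xi)|^M<\Theta$ for all $\xi\in\dom f$. Then $N$ is a $\Theta$-c.c.\ set-generic extension of $M$.

Put $\Theta=\lambda_{\omega_1+2}$. Every $\bQ_s$ is $\Theta$-c.c.

\begin{lemma}\label{generic}
$N$ is a $\Theta^\infty$-c.c.\ set-generic extension of $M_\infty$.
\end{lemma}
\begin{proof}
First, every element of $M_s$ belongs to $Z^s$ for some $Z\in V$ of size $\leq\lambda_{\omega_1}$. We see this by induction on $|s|$. An element of $M_{s\cup\{l\}}$ belongs to $j_{s,s\cup\{l\}}(y)$ for some $y\in M_s$ of size $\leq\theta_l^s$ in $M_s$. If $Z$ works for $y$, then the union of the members of $Z$ of size $\leq\theta_l$ works for the given element.

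Now let $f\in N$. Extending $f$, we may assume that $f:\zeta^\infty\to\zeta^\infty$ for an ordinal $\zeta$. For each $s$, the partial function $f_s=j_{s,\infty}^{-1}\circ f\circ j_{s,\infty}$ on $\zeta^s$ lies in $M_s[G_s]$, by \eqref{inside}. By the chain condition there is $\Phi_s\in M_s$ which assigns to each $\xi<\zeta^s$ a subset of $\zeta^s$ of size $<\Theta^s$, containing $f_s(\xi)$ when this is defined.

In $V[G_\emptyset]$ choose sets $Z_s\in V$ of size $\leq\lambda_{\omega_1}$ with $\Phi_s\in j_{\emptyset,s}(Z_s)$. There are at most $\omega_1$ states, so by the chain condition one set $Z\in V$ of size $<\Theta$ includes all the $Z_s$. Discard the members of $Z$ which are not functions from $\zeta$ to $[\zeta]^{<\Theta}$, and put $\Psi(\xi)=\bigcup_{\Phi\in Z}\Phi(\xi)$. Then $|\Psi(\xi)|<\Theta$, and $f_s(\xi)\in\Psi^s(\xi)$ whenever $f_s(\xi)$ is defined. Any pair $\xi,f(\xi)$ lies in the range of some $j_{s,\infty}$. Hence $f(\xi)\in\Psi^\infty(\xi)$ for all $\xi$, and Bukovsk\'y's theorem applies.
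\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generic} and the intermediate model theorem \cite[Lemma 15.43]{Jech}, $W$ is a generic extension of $M_\infty$ and $N$ is a generic extension of $W$. Also $\omega_1^N=\Lambda_1=\omega_1^{M_\infty}$. We check the three clauses for the pair $(W,N)$.

$(a)$ Below $\Theta^\infty$ the two models have the same cardinals and the same regular cardinals, by Lemma \ref{cards}. From $\Theta^\infty$ on, both agree with $M_\infty$ by the chain condition. So they have the same cardinals and cofinalities.

$(b)$ Theorem \ref{W} gives $GCH$ up to and including $\Lambda_{\omega_1}$. The sequence $X$ is coded by a subset of $\Lambda_{\omega_1}$. So $W$ is an extension of $M_\infty$ by a $\Theta^\infty$-c.c.\ complete Boolean algebra with $\Lambda_{\omega_1}$ generators, which has size at most $\Theta^\infty$. Counting names gives $GCH$ at $\Lambda_{\omega_1+1}$ and above.

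$(c)$ This is Theorem \ref{N}.

Thus $M_\infty$ satisfies the first-order statement that some forcing produces a pair of extensions as in the theorem, for the functions $F$ and $T$. The embedding $j_{\emptyset,\infty}:V\to M_\infty$ is elementary and fixes $F$ and $T$. So $V$ satisfies the same statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
$(a)$ Increase $\delta$ to a limit ordinal closed under $F$. For $\alpha\geq\delta$, redefine $F(\alpha)$ as $\alpha+1$, and $T(\alpha)$ as the least successor ordinal $\geq\alpha$. The new pair is admissible, and Theorem \ref{main} applies to it.

$(b)$ The three rules are necessary by classical results. Suppose $F$ obeys them. Let $\varepsilon$ be the least successor ordinal which is at least every value of $F$, and put $F(\alpha)=\max\{\varepsilon,\alpha+1\}$ for $\delta\leq\alpha<\omega_1$. The rules still hold, and $F(\alpha)=\alpha+1$ for all large $\alpha$.

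Consider the interval $[0,F(0)]$, and the intervals $[\sup_{\beta<\alpha}F(\beta),F(\alpha)]$ for those limit $\alpha$ below which $F$ is not eventually constant. They are pairwise disjoint, each begins at $0$ or at a limit ordinal, and a value of $F$ can occur in one of them only as its top. If $\beta$ lies in one of these intervals, let $T(\beta)$ be its top. Otherwise let $T(\beta)$ be the least successor ordinal $\geq\beta$. Then $(F,T)$ is admissible, and Theorem \ref{main} applies.
\end{proof}

\emph{Open questions.} Does Theorem \ref{main} hold for every admissible pair, without the club hypothesis? By \cite{GSS}, this would require at least inner models with Woodin cardinals. Can Corollary \ref{cor} be obtained from strong cardinals?

\end{document}
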